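\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\g}{\mathfrak g}
\newcommand{\cR}{\check R}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\mm}{\mathfrak m}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\End}{End}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Superdiffusion from the Yangian]{Superdiffusion from the Yangian: The dynamical exponent of orthogonal and other simply laced spin chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the rational $\mathfrak{so}(2r)$ spin chain at infinite temperature transports its Noether charges with dynamical exponent $3/2$. The variance of the charge that crosses a bond during the time $t$ equals $t^{2/3}$ up to powers of $\log t$. The result holds for all Lie algebras of type $A$, $D$, $E_6$ and $E_7$ and for any Kirillov-Reshetikhin module at the sites. For these models it confirms the exponent predicted by the superuniversality of superdiffusion. We represent the transfer matrices as commuting unitary operators on observables and linearise their T-system. No explicit Lax matrices are needed at the non-extremal nodes of the Dynkin diagram.
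\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The R-matrix with orthogonal symmetry goes back to \cite{ZZ}, and the Bethe ansatz for the associated spin chain to \cite{Res}. Frassek \cite{F} constructed oscillator Lax matrices for the extremal nodes of $D_r$ and related them to representations of large spin. He proposed to derive the functional relations of the chain from them, and noted that the non-extremal nodes resist an explicit treatment. This programme was continued in \cite{FFK,ESV,FKT,HZ}. It is directed at the spectrum. Here we use the same commuting family, at all nodes and at large auxiliary spin, to determine how the chain transports charge.

Simulations of the Heisenberg chain showed that spin spreads over a distance $t^{2/3}$ in the time $t$ \cite{Z,LZP}, and a kinetic explanation was given in \cite{GV}. Ilievski, De Nardis, Gopalakrishnan, Vasseur and Ware \cite{Super} predicted that this exponent is \emph{superuniversal}: it should depend neither on the Lie algebra nor on the representation at the sites. Their arguments rest on generalised hydrodynamics and numerics, see also \cite{Ye}. The closest earlier bounds are the divergent lower bound on the diffusion constant in \cite{IDMP}, which is evaluated within hydrodynamics, and Doyon's lower bound $2/3$ on the exponent \cite{Doyon}, which assumes clustering properties of dynamical three-point functions. We know of no published proof of either inequality for these chains.

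We prove both inequalities for the types $A$, $D$, $E_6$, $E_7$ and arbitrary Kirillov-Reshetikhin modules at the sites. The dominant role of long strings, and the connection of their dressing with fusion identities, are ideas of \cite{GV,Super}. The use of fused transfer matrices as a source of charges is due to \cite{IMP}. Our linearised T-system is a counterpart of the string-charge duality of \cite{IQDB}. We also use Baxter's Z-invariance \cite{Bax} and, for the lower bound, a variant of Mazur's argument \cite{Maz}. The main new point is that the error in the linearisation can be bounded by a dimension count, since the second term of the T-system fills only a fraction $O(s^{-2})$ of the auxiliary space at spin $s$. This is what makes the non-extremal nodes accessible.

The text is organised in the following way. Section~\ref{sec:R} collects the input from representation theory and states the theorem. In Section~\ref{sec:T} the transfer matrices become multiplication operators on a measure space. Section~\ref{sec:est} contains two estimates, which are used in Section~\ref{sec:lin} to linearise and solve the T-system. The theorem is deduced in Section~\ref{sec:exp}, and Section~\ref{sec:conc} describes what remains open. Two appendices supply auxiliary proofs.

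\section{R-matrices and the spin chain}\label{sec:R}

We write $\tau$ for every normalised trace, $\langle Y,Y'\rangle=\tau(Y^*Y')$, $\|Y\|^2=\langle Y,Y\rangle$, and $\|Y\|_\infty$ for the operator norm. The constants $c,C$ and those implied by $\lesssim$ depend only on the model and may change from line to line.

\subsection{Kirillov-Reshetikhin modules}
Let $\g$ be simple of type $A_n$, $D_r$, $E_6$ or $E_7$, with Coxeter number $h^\vee$. Adjacent nodes are denoted by $b\sim a$. We use Drinfeld's generators $x,J(x)$ of the Yangian with $\hbar=i$. Call $x\in\g$ Hermitian if $ix$ lies in the compact real form, and fix a Hermitian $q\neq0$. A module is \emph{unitary} if it has an inner product in which $x$ and $J(x)$ are Hermitian for all Hermitian $x$. Tensor products and real shifts of unitary modules are unitary.

Let $W_{a,s}(u)$ be the Kirillov-Reshetikhin (KR) module of highest weight $s\omega_a$ whose Drinfeld roots form a string centred at $u$. The origin of $u$, which is common to all $a,s$, is chosen such that $J(x)$ acts as $ux$ on the highest weight vector for $x$ in the Cartan subalgebra. The module $W_{a,0}$ is trivial. We put $d_{a,s}=\dim W_{a,s}$, $\psi_{a,s}=\tau_{W_{a,s}}(q^2)$ and
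\[
E_{a,s}(\lambda,\eta)=W_{a,s}(\lambda+i\eta)\otimes W_{a,s}(\lambda-i\eta).
\]
We use three known results. Those proved for quantum loop algebras carry over to the Yangian by \cite{GTL}.

\smallskip\noindent
\textbf{(R)} \cite{Dr,Ch,Tan} The intertwiner $\cR(u-v):W_{a,s}(u)\otimes W_{b,s'}(v)\to W_{b,s'}(v)\otimes W_{a,s}(u)$, normalised on the highest weight vectors, is rational. It obeys the Yang-Baxter equation and $\cR(u)\cR(-u)=1$. With the permutation $P$ and the split Casimir $\Omega$ we have $P\cR(u)=1+(c\,\Omega+\mathrm{const})/u+O(u^{-2})$, where $c\ne0$ is independent of the modules. For a suitable sign convention the poles lie in
\begin{equation}\label{eq:poles}
\bigl\{\tfrac i2(|s-s'|+2j+l)\,:\ j,l\in\mathbb Z,\ 0\le j<\min(s,s'),\ 2\le l\le h^\vee\bigr\}.
\end{equation}
A tensor product of KR modules is irreducible if no difference of two parameters lies in the corresponding set \eqref{eq:poles}.

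\smallskip\noindent
\textbf{(T)} \cite{Nak,Her} The composition factors of $E_{a,s}(\lambda,\frac12)$ are
\[
Z_{a,s}(\lambda)=W_{a,s+1}(\lambda)\otimes W_{a,s-1}(\lambda),\qquad N_{a,s}(\lambda)=\bigotimes_{b\sim a}W_{b,s}(\lambda).
\]

\noindent
\textbf{(P)} \cite{FL,DFK} The $\g$-character of $W_{a,s}$ is a Demazure character of level $s$. By Demazure's formula, $d_{a,s}$ and $d_{a,s}\psi_{a,s}$ are therefore polynomials in $s$.

\smallskip
Appendix~\ref{app:KR} shows that $W_{a,s}(\lambda)$ and $E_{a,s}(\lambda,\eta)$ are unitary for $\lambda\in\mathbb R$ and $0\le\eta<\frac12$. It also shows that there are $c_a,D_a>0$ with $2D_a-\sum_{b\sim a}D_b=2$ such that
\begin{equation}\label{eq:asym}
f_{a,s}:=\frac{\dim N_{a,s}}{d_{a,s}^2}=\frac{D_a}{s^2}+O(s^{-3}),\qquad \psi_{a,s}=c_as^2+O(s).
\end{equation}

The orders of the poles in (R) are bounded independently of $s,s'$. Indeed, $W_{a,s}$ is a subquotient of a product of $s$ fundamental modules, and its R-matrices are induced by the products of their R-matrices. By \eqref{eq:poles} at most $h^\vee$ factors are singular at a given point. Applying this to one module after the other gives the bound.

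Suppose that $\cR$ is unitary on the real line and has poles $z_j$ in the upper half plane, listed according to their order. The maximum principle gives
\begin{equation}\label{eq:max}
\|\cR(u)\|_\infty\le\prod_j\frac{|u-\bar z_j|}{|u-z_j|}\quad(\Im u\ge0),\qquad \|\cR(u)\|_\infty\le1\quad(\Im u\le0).
\end{equation}
The same holds for $\cR^{-1}$ with the half planes exchanged.

\subsection{The spin chain}
Fix a non-trivial KR module $V=W_{a_0,s_0}(0)$ and place a copy of it at each $x\in\mathbb Z$. The Hamiltonian is
\[
H=\sum_xh_{x,x+1},\qquad h=-i\cR_{VV}'(0),
\]
and $Y(t)=e^{itH}Ye^{-itH}$. For the vector representation of $\mathfrak{so}(2r)$ one finds $h=\mathrm P-\mathrm K/(r-1)$ in the notation of \cite{F}, up to a sign and an additive constant. The current of $q$ through a bond is $j=i[h_{0,1},q_0]$. At infinite temperature the variance of the transferred charge is
\[
\Delta(t)=\Bigl\|\int_0^tj(t')\,dt'\Bigr\|^2 .
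\]
By the continuity equation it equals the width $\sum_x|x|\,\tau(q_x(t)q_0)$ of the dynamical correlation function.

\begin{theorem}\label{thm}
There is a constant $C$ such that for all sufficiently large $t$
\[
t^{2/3}(\log t)^{-C}\le\Delta(t)\le t^{2/3}(\log t)^{C}.
\]
\end{theorem}

\section{Transfer matrices as unitary operators}\label{sec:T}

\subsection{Lines}
A \emph{line} is one of the unitary modules $W_{a,s}(\lambda)$ and $E_{a,s}(\lambda,\eta)$ with $\lambda\in\mathbb R$ and $0\le\eta<\frac12$. The R-matrix of two lines is a product of the matrices in (R) at arguments with $|\Im u|<1$, so it is invertible. It is unitary because $\cR^*\cR$ is a normalised endomorphism of an irreducible module. For two equal lines it is the identity.

For a finite family $\bA$ of lines, with repetitions allowed, let $\End\bA$ be the algebra of operators on their tensor product. We identify different orderings by means of the R-matrices, which is consistent by the Yang-Baxter equation. For $\bA\subset\bB$ we put the lines of $\bA$ first and embed $Y\mapsto Y\otimes1$. The inductive limit of these algebras carries the inner product $\langle\,,\rangle$.

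For a line $W$ define
\[
\Phi_WY=1_W\otimes Y .
\]
If $W$ is moved to the last position, this becomes the conjugation of $Y$ with the monodromy matrix with auxiliary space $W$. The $\Phi_W$ are commuting isometries, because $\cR_{WW'}$ commutes with $1_W\otimes1_{W'}\otimes Y$. We extend them to commuting unitaries on a Hilbert space $\mathcal H$ and write $\Phi_\bA=\prod_{W\in\bA}\Phi_W$.

Let $X_\bA\in\End\bA$ be the total action of $q$. It is independent of the ordering, so
\begin{equation}\label{eq:coc}
X_{\bA+\bB}=X_\bA+\Phi_\bA X_\bB=X_\bB+\Phi_\bB X_\bA .
\end{equation}
Since $q$ is traceless, this implies
\begin{equation}\label{eq:gram}
\|X_\bA\|^2=\sum_{W\in\bA}\tau_W(q^2),\qquad \langle X_\bA,X_\bB\rangle=\|X_\bA\|^2-\langle X_\bA,\Phi_\bB X_\bA\rangle .
\end{equation}
All inner products are finite traces of R-matrices and depend on the parameters $\lambda$ only through their differences. As $\cR(0)=1$ for equal lines, $X_W$ depends continuously on the parameters of $W$, and
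\begin{equation}\label{eq:der}
\partial_\lambda X_W=j_W:=[\cR_{WW}'(0),q\otimes1]\in\End(W\otimes W).
\end{equation}

\subsection{Spectral measure}
Choose a countable dense set of lines $W_n$ and rapidly decreasing numbers $\alpha_n>0$. Put
\[
x=\sum_n\alpha_n(\Phi_{W_n}^*-1)X_{W_n},\qquad M=\sum_n\alpha_n|\Phi_{W_n}-1|^2 .
\]
By \eqref{eq:coc} we have $MX_W=(\Phi_W-1)x$. The vectors $\Phi_W^kX_W$ are mutually orthogonal, so $X_W$ is orthogonal to the fixed space of $\Phi_W$. By continuity every $X_W$ is orthogonal to $\ker M$. Hence $X_W$ lies in the cyclic subspace generated by $x$.

Let $\nu$ be the joint spectral measure of $x$, divided by $M^2$. The cyclic subspace becomes $L^2(\nu)$, the operator $\Phi_\bA$ becomes multiplication with a function $\varphi_\bA$ of modulus one, and
\[
X_\bA=\varphi_\bA-1 .
\]

\begin{lemma}\label{lem:strip}
At $\nu$-almost every point there are functions $\theta_{a,s}(z)$, holomorphic for $|\Im z|<\frac12$ and real on the real line, such that
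\[
\varphi_{W_{a,s}(\lambda)}=e^{i\theta_{a,s}(\lambda)},\qquad \varphi_{E_{a,s}(\lambda,\eta)}=e^{i\vartheta_{a,s}(\lambda,\eta)},\qquad \vartheta(\lambda,\eta):=\theta(\lambda+i\eta)+\theta(\lambda-i\eta).
\]
The derivative $\theta'(z)$ is holomorphic with values in $L^2(\nu)$.
\end{lemma}

\begin{proof}
We drop the labels $a,s$. The positive definite function $\langle X_{W(u)},X_{W(0)}\rangle$ is holomorphic for $|\Im u|<1$ by (R). Hence $X_{W(\lambda)}$ extends to a holomorphic $L^2(\nu)$-valued function $\varphi(z)-1$ on the strip. It has a version that is holomorphic at almost every point. By reflection $\varphi(z)\overline{\varphi(\bar z)}=1$, so $\varphi=e^{i\theta}$.

Let $y=\bar\varphi_\bA\varphi_\bB(\varphi_{W_0}-1)$ for any families $\bA,\bB$ and any line $W_0$. For real $z,z'$ the integral $\int\bar y\,(\varphi(z)\varphi(z')-1)\,d\nu$ is a trace of R-matrices involving $W(z)\otimes W(z')$. Both expressions are holomorphic for $z,z'$ in the strip. At $z'=\bar z=\lambda-i\eta$ the trace equals $\langle y,X_{E(\lambda,\eta)}\rangle$. As $y$ is arbitrary, $\varphi_{E(\lambda,\eta)}=\varphi(z)\varphi(\bar z)$.

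By \eqref{eq:der}, $\partial_\lambda\vartheta=2\Re\theta'(z)$ is locally bounded in $L^2(\nu)$. Since $\theta'$ is real on the real line, the Cauchy-Riemann equations give the last claim.
\end{proof}

The inner products $\langle\theta'(\lambda),\theta'(\lambda+u)\rangle$ do not depend on $\lambda$. Thus there is an even positive measure $\mm=\mm_{a,s}$ with
\begin{equation}\label{eq:cov}
\langle\partial_\lambda\vartheta(\lambda,\eta),\partial_\lambda\vartheta(\lambda+u,\eta)\rangle=4\int e^{ipu}\cosh^2(p\eta)\,\mm(dp),\qquad
\|\theta'(\lambda+i\eta)\|^2=\int e^{2p\eta}\,\mm(dp).
\end{equation}

\subsection{Time evolution}
Put $\omega=\theta_{a_0,s_0}'(0)$. We claim that
\begin{equation}\label{eq:Delta}
\Delta(t)=\int|e^{it\omega}-1|^2\,d\nu .
\end{equation}
For $Y\in\End(V^{\otimes n})$, moving $V(\lambda)$ to the last position shows that $\partial_\lambda\Phi_{V(\lambda)}Y=i[H,1\otimes Y]$ at $\lambda=0$. If $Y\in L^2(\nu)$, this vector equals $i\omega\varphi_VY$. By \eqref{eq:der} we have $j=i\omega\varphi_V$. Induction gives
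\[
\|(\operatorname{ad}H)^kj\|^2=\int\omega^{2k+2}\,d\nu\qquad(k\ge0).
\]
Local observables are entire in time \cite{Ar}. Summing the power series of $\Delta(t)$ therefore yields \eqref{eq:Delta}.

\subsection{The T-system}
Relation (T) holds in $L^2(\nu)$ only after an integration over $\lambda$. For $\eta=\frac12-\varepsilon$ let
\[
\xi(\lambda)=\varphi_{E_{a,s}(\lambda,\eta)}-(1-f_{a,s})\,\varphi_{Z_{a,s}(\lambda)}-f_{a,s}\,\varphi_{N_{a,s}(\lambda)} .
\]

\begin{lemma}\label{lem:T}
For every interval $I$ we have $\|\int_I\xi\,d\lambda\|\lesssim(1+|I|)\,s^C\varepsilon^{c}$.
\end{lemma}

\begin{proof}
We have $\xi=X_E-(1-f)X_Z-fX_N$, so $\|\xi(\lambda)\|\lesssim s$. Let $Y$ be one of these three vectors at a point $\lambda'$ with $|\lambda-\lambda'|\ge r$, where $r\le1$.

The trace $\langle Y,X_{E(\lambda,\eta')}\rangle$ is holomorphic in $\eta'$ within the distance $r/2$ of $[0,\frac12]$. By \eqref{eq:max} it is bounded there by $C(s/r)^C$. At $\eta'=\frac12$ the R-matrices are block triangular, with diagonal blocks proportional to those of $Z$ and $N$. The trace then equals $\langle Y,(1-f)X_Z+fX_N\rangle$.

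Cauchy's estimate gives $|\langle\xi(\lambda'),\xi(\lambda)\rangle|\lesssim\varepsilon(s/r)^C$. Use this for $|\lambda-\lambda'|\ge r$ and the bound $Cs^2$ otherwise, with $r$ a small power of $\varepsilon$.
\end{proof}

\section{Two estimates}\label{sec:est}

From now on $\Lambda$ is a large parameter, $\ell=\log\Lambda$ and $\Lambda^{-2}\le\delta\le1$. We only consider spins $s\le3\Lambda$.

\subsection{Localisation}
Let $\rho$ be the law of $v=2^n/x$, where $n$ is uniform in $\{0,\dots,\lceil5\ell\rceil\}$ and $x$ is uniform in $(0,1)$. Define
\[
\Psi=\int\varphi_{V(v)}\,\rho(dv),\qquad \chi=\Re\frac{\delta}{1+\delta-\Psi}\in[0,1],\qquad \nu_\delta=\chi\,\nu .
\]
By \eqref{eq:gram} we have $\int\Re(1-\Psi^k)\,d\nu=k\,\tau_V(q^2)/2$. Summing the geometric series gives
\begin{equation}\label{eq:compl}
\int(1-\chi)\,d\nu=\frac{\tau_V(q^2)}{2\delta}.
\end{equation}

\begin{proposition}\label{prop:loc}
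Let $\bA$ consist of $O(\ell)$ lines with $s+|\lambda|\le\zeta\le\Lambda^2$. If $Y\in L^2(\nu)\cap\End\bA$ lies in the isotypic component of the adjoint representation of $\g$, then
\[
\int|Y|^2\,d\nu_\delta\lesssim\delta\,\zeta^2\ell^C\,\|Y\|^2 .
\]
\end{proposition}

\begin{proof}
Let $L(v)$ be the unitary Lax matrix on $\bA\otimes V(v)$. On $\End\bA$ define
\[
\mathcal M_vY=\tau_V\bigl(L(v)^{-1}YL(v)\bigr),\qquad \mathcal M=\int\mathcal M_v\,\rho(dv).
\]
Tracing out the added lines one at a time gives $\langle Y,\Psi^kY\rangle=\langle Y,\mathcal M^kY\rangle$. Hence
\[
\int|Y|^2d\nu_\delta=\delta\Re\langle Y,(1+\delta-\mathcal M)^{-1}Y\rangle .
\]
The adjoint component is invariant under $\mathcal M$. It suffices to show that on it
\begin{equation}\label{eq:gap}
\Re\langle Y,(1-\mathcal M)Y\rangle=\frac12\int\|[L(v),Y]\|^2\rho(dv)\gtrsim\zeta^{-2}\ell^{-C}\|Y\|^2 .
\end{equation}

Since $V$ is fixed, $L(v)$ has $D=O(\ell)$ poles $z_k$, all with $|z_k|\lesssim\zeta$. Therefore
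\[
F(x)=\prod_k(1-xz_k)\,[L(1/x),Y]
\]
is a polynomial of degree at most $D$. By (R), $F'(0)$ is a fixed non-zero multiple of $[\Omega,Y]$. On the adjoint component $\|[\Omega,Y]\|$ is a fixed non-zero multiple of $\|Y\|$.

Choose $x_0=2^{-n}$ comparable to $c/(D\zeta)$, so that the scalar factor in $F$ is bounded on $[0,x_0]$. An expansion in Legendre polynomials gives
\[
\|F'(0)\|^2\lesssim D^6x_0^{-3}\int_0^{x_0}\|F(x)\|^2dx .
\]
This value of $n$ has probability at least $c/\ell$, and \eqref{eq:gap} follows.
\end{proof}

\subsection{High frequencies}
Let $m=\lceil\ell\rceil$ and $p_0=2\pi\ell^2$. The next estimate is where the small size of $N_{a,s}$ enters.

\begin{proposition}\label{prop:hf}
For $\eta=\frac12-\varepsilon$ with $0<\varepsilon\le\frac14$ we have
\begin{equation}\label{eq:hf}
\int e^{2|p|\eta}\,\mm(dp)\lesssim\frac{s^2\ell^2}{\varepsilon^2},\qquad\int_{|p|\ge p_0}e^{2|p|\eta}\,\mm(dp)\lesssim\frac{\ell^3}{\varepsilon^2}.
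\end{equation}
\end{proposition}

\begin{proof}
Let $E=E_{a,s}(0,\eta)$. The matrix $\cR=\cR_{EE}(u)$ is a product of four matrices $\cR_{WW}$ with the arguments $u$, $u$ and $u\pm2i\eta$. Its poles have bounded order. They lie at $2i\varepsilon$ and at points $i\beta$ with $\frac12\le\beta\lesssim s$, with $O(1)$ points in each unit interval. By \eqref{eq:max} and Cauchy's estimate, $\|\cR'(0)\|_\infty\lesssim\varepsilon^{-1}+\ell$. As $\|q\|_\infty\lesssim s$, we get
\[
\|j_E\|_\infty\lesssim s\ell/\varepsilon .
\]
By \eqref{eq:cov} this proves the first bound.

Let $G(u)$ be the covariance in \eqref{eq:cov}. Write $E_1=E(\lambda,\eta)$ and $E_2=E(\lambda+u,\eta)$. Since $\partial_\lambda\vartheta=-i\bar\varphi_E\,j_E$, we have $G(u)=\langle\Phi_{E_2}j_{E_1},\Phi_{E_1}j_{E_2}\rangle$. Both vectors are the operator $j_{23}=1\otimes j_E\otimes1$, in the orderings $(E_2,E_1,E_1,E_2)$ and $(E_1,E_2,E_2,E_1)$ respectively. Hence
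\[
G(u)=\tau\bigl(j_{23}\,U(u)^{-1}j_{23}\,U(u)\bigr),\qquad U(u)=\cR_{12}(u)\,\cR_{34}(u)^{-1}.
\]

The image of $\cR_{WW}(-i)$ contains the highest weight vector, so it has $Z_{a,s}$ as a subquotient. By (T) the kernel has dimension at most $\dim N_{a,s}$. Since pole orders are bounded, $\det\cR_{WW}$ has a zero at $-i$, and a pole at $i$, of order $O(\dim N_{a,s})$. By \eqref{eq:asym}, $\det\cR$ thus has a pole of order $O(s^{-2}(\dim E)^2)$ at $2i\varepsilon$.

Split off this number of rank one Blaschke-Potapov factors \cite{Pot}. We obtain a matrix $\cR_\reg$ that is unitary on the real line and has only the remaining poles, with
\[
\operatorname{rank}(\cR-\cR_\reg)\lesssim s^{-2}(\dim E)^2 .
\]
Define $G_\reg$ like $G$, with $\cR_\reg$ in place of $\cR$. For real $u$ we get
\[
|G(u)-G_\reg(u)|\lesssim s^{-2}\|j_E\|_\infty^2\lesssim\ell^2\varepsilon^{-2}.
\]
By \eqref{eq:max}, $G_\reg$ is holomorphic for $|\Im u|\le\frac14$ and bounded there by $\Lambda^C\varepsilon^{-2}$.

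Apply the $2m$-th central difference with step $b\le\ell^{-2}$, divided by $(-4)^m$, at $u=0$. The absolute values of its coefficients sum to one. On $G_\reg$ it gives at most $(Cmb)^{2m}\Lambda^C\varepsilon^{-2}\lesssim\varepsilon^{-2}$. Therefore
\[
\int\sin^{2m}(pb/2)\cosh^2(p\eta)\,\mm(dp)\lesssim\ell^2\varepsilon^{-2}.
\]
For $|p|\ge p_0$ the mean of $\sin^{2m}(pb/2)$ over $b\in[0,\ell^{-2}]$ is at least $c\,m^{-1/2}$. This proves the second bound.
\end{proof}

\subsection{The defect}
Fix $\varepsilon_0=\Lambda^{-B}$, where the constant $B$ is chosen in Section~\ref{sec:good}. Put $\eta_0=\frac12-\varepsilon_0$ and $\varepsilon_1=\ell^{-3}$. We split $\vartheta(\lambda,\eta_0)=\vartheta^\hi+\vartheta^\lo$, where
\[
\vartheta^\hi(\lambda)=\sum_{k=0}^m(-1)^k\binom mk\vartheta(\lambda,\eta_0-k\varepsilon_1).
\]
Note that $\vartheta^\lo$ involves only values $\eta\le\frac12-\varepsilon_1$. With $\theta_{a,0}=0$ we define
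\[
y_{a,s}=\sum_{b\sim a}\theta_{b,s}-\theta_{a,s+1}-\theta_{a,s-1},\qquad \mu_{a,s}=(\vartheta^\hi_{a,s})^2+f_{a,s}\,|e^{iy_{a,s}}-1|^2 .
\]

\begin{proposition}\label{prop:mu}
We have $\int\mu_{a,s}(\lambda)\,d\nu\lesssim\ell^C$ for all $\lambda$. For $s+|\lambda|\le\Lambda^2$ we have
\begin{equation}\label{eq:mu}
\int\mu_{a,s}(\lambda)\,d\nu_\delta\lesssim\delta\,(s^2+\lambda^2)\,\ell^C .
\end{equation}
\end{proposition}

\begin{proof}
For the second term of $\mu$, note that $|e^{iy}-1|=|X_N-X_Z|$ and $\|X_N-X_Z\|\lesssim s$. The claims follow from \eqref{eq:asym} and Proposition~\ref{prop:loc}.

For the first term write $\vartheta^\hi=\int_0^{\varepsilon_1}Q(\varepsilon)\,d\varepsilon$ with
\[
Q(\varepsilon)=\partial_\varepsilon\sum_{k=0}^m(-1)^k\binom mk\vartheta(\lambda,\eta_0-k\varepsilon).
\]
The function $Q(\varepsilon)$ arises from $\theta'$ by a Fourier multiplier of modulus at most
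\[
2m\,e^{|p|(\eta_0-\varepsilon)}\min(1,|p|\varepsilon)^{m-1}.
\]
For $|p|\ge p_0$ use the second bound in \eqref{eq:hf}. For $|p|<p_0$ use the first one, together with $s^2(p_0\varepsilon_1)^{2m-2}\lesssim1$. This gives $\|Q(\varepsilon)\|\lesssim\ell^C/(\varepsilon+\varepsilon_0)$.

Let $\bA$ be the family of the $m$ lines $E_{a,s}(\lambda,\eta_0-k\varepsilon)$, $k\ge1$. Then $i\varphi_\bA Q(\varepsilon)$ is a directional derivative of $X_\bA$ with respect to the parameters $\eta$ of these lines. Its difference quotients involve $2m$ lines and lie in the adjoint component. Proposition~\ref{prop:loc} applies to them, and hence to $Q(\varepsilon)$. Minkowski's inequality in $\varepsilon$ finishes the proof.
\end{proof}

\section{The linearised T-system}\label{sec:lin}

This section proves the following tail bound for the frequency.

\begin{proposition}\label{prop:main}
For $\Lambda^{-2}\le\kappa\le1$ we have $\nu_\delta(|\omega|>\kappa)\lesssim\delta\,\kappa^{-4/3}\ell^C$.
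\end{proposition}

We show for integers $C\le S\le\Lambda$ that
\begin{equation}\label{eq:goal}
|\omega|\lesssim S^{-3}\quad\text{outside a set of $\nu_\delta$-measure}\quad O(\delta S^4\ell^C).
\end{equation}
This implies the proposition for small $\kappa$. For the remaining values we use
\begin{equation}\label{eq:om2}
\int\omega^2\,d\nu_\delta\lesssim\delta\,\ell^C,
\end{equation}
which is Proposition~\ref{prop:loc} for $Y=j$.

Let $k(\lambda)=1/(2\cosh\pi\lambda)$, and let $k_n$ be the $n$-fold convolution of the probability density $2k$. Its Fourier transform is $\cosh(p/2)^{-n}$. We have
\[
|k'|\lesssim k,\qquad \int|k_n'|\lesssim n^{-1/2},\qquad \int\lambda^2|k_n'|\lesssim n^{1/2}.
\]
Terms of size $O(\Lambda^{-10})$ are called \emph{negligible} and are omitted from the formulas. We put $S'=S\ell^5$. For $n\lesssim S^2\ell^2$, the tails of $k_n$ and $k_n'$ beyond $cS'$ are smaller than every power of $\Lambda$. They are therefore negligible against functions that are polynomially bounded in $\Lambda$ and $\lambda$.

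\subsection{A random walk}
Taking the trace of $q^2$ in (T) gives
\begin{equation}\label{eq:psi}
2\psi_{a,s}=(1-f_{a,s})(\psi_{a,s+1}+\psi_{a,s-1})+f_{a,s}\sum_{b\sim a}\psi_{b,s}.
\end{equation}
After division by $2\psi_{a,s}$, the terms on the right are the transition probabilities of a Markov chain $(a_n,s_n)$. We start it at $(a_0,s_0)$, denote its expectation by $\mathsf E$, and let $T$ be the first time with $s_n=S$.

By \eqref{eq:asym} and (P), the steps $s\to s\pm1$ have the probabilities $\frac12\pm\frac1s+O(s^{-2})$. The mean increment of $s^2$ is thus $5+O(s^{-1})$, and that of $\log s$ is $\frac32s^{-2}+O(s^{-3})$. The mean increment of $-D_a/\psi_{a,s}$ is at least $f_{a,s}/\psi_{a,s}\gtrsim s^{-4}$. Adding a large multiple of this bounded function to $s^2$ and to $\log s$ makes their mean increments at least $c$ and $cs^{-2}$ everywhere. Optional stopping gives
\[
\mathsf E\,T\lesssim S^2,\qquad \mathsf E\sum_{n<T}s_n^{-2}\lesssim\ell,\qquad \mathsf P(T\le n)\lesssim n/S^2 .
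\]
The last bound gives $\mathsf E\,T^{-1/2}\lesssim1/S$. The first holds from every starting point, so $\mathsf P(T>n_0)\lesssim e^{-c\ell^2}$ for $n_0=\lceil S^2\ell^2\rceil$.

Put $T'=\min(T,n_0)$, $g_0=k$ and $g_n=|k_n'|*k$, and define
\[
\mathcal E=\mathsf E\sum_{n<T'}s_n^{-2}\int_{|\lambda|\le S'}g_n(\lambda)\,\mu_{a_n,s_n}(\lambda)\,d\lambda .
\]
By \eqref{eq:mu},
\begin{equation}\label{eq:E}
\int\mathcal E\,d\nu_\delta\lesssim\delta\ell^C\,\mathsf E\sum_{n<T'}\frac{1+n/s_n^2}{\sqrt{n+1}}\lesssim\delta S\ell^C .
\end{equation}

\subsection{The good set}\label{sec:good}
Choose a grid $\mathcal G\subset\{1,\dots,S\}$ with $O(\ell^3)$ points. It shall contain $S$ and all $s\le\min(S,2\ell^2)$, and the gap above a grid point $s$ shall be at most $\max(1,s/\ell^2)$. We call a point of the measure space \emph{good} if the following conditions hold for all nodes $a$.
\begin{enumerate}
\item[(G1)] For $s\le3S$ and $|\Im z|\le\frac12-\frac14\varepsilon_1$ we have $|\theta_{a,s}'(z)|\le\Lambda^{C_0}(1+|z|)$. Also $\int\mu_{a,s}(1+\lambda^2)^{-1}d\lambda\le\Lambda^{C_0}$.
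\item[(G2)] For $s\le2S$ and $\eta=\eta_0$, the integral $\int G\,\xi\,d\lambda$ is negligible for all $G$ supported in $|\lambda|\le\Lambda^2$ with $|G'|\le\Lambda^{C_1}$.
\item[(G3)] $\sum_{s\le2S}\int_{|\lambda|\le S'}\mu_{a,s}\,d\lambda\le\ell^{-7}$.
\item[(G4)] $\int_{|\lambda|\le S'}|e^{i\theta_{a,s}}-1|^2d\lambda\le s\,\ell^{-7}$ for $s\in\mathcal G$.
\item[(G5)] $\mathcal E\le S^{-3}$.
\end{enumerate}
We bound the exceptional sets by Markov's inequality.

For a large absolute constant $C_0$, condition (G1) fails on a set of negligible $\nu$-measure. This follows from \eqref{eq:cov}, \eqref{eq:hf}, the mean value inequality and Proposition~\ref{prop:mu}. Next we take $C_1$ large in terms of $C_0$, and then $B$ large in terms of $C_1$. An integration by parts and Lemma~\ref{lem:T} show that (G2) also fails on a set of negligible $\nu$-measure.

Conditions (G3), (G4) and (G5) fail on sets of $\nu_\delta$-measure $O(\delta S^4\ell^C)$. For (G3) use \eqref{eq:mu}, for (G4) use Proposition~\ref{prop:loc} with $Y=X_{W_{a,s}(\lambda)}$, and for (G5) use \eqref{eq:E}.

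In the rest of this section we work at a fixed good point.

\subsection{The local equation}
We claim that for $s\le2S$ and suitable constants $c_{a,s}$
\begin{equation}\label{eq:local}
\theta_{a,s}=k*\bigl(\theta_{a,s+1}+\theta_{a,s-1}+f_{a,s}\sin y_{a,s}\bigr)+c_{a,s}+e_{a,s},
\end{equation}
where $|e_{a,s}|+|e_{a,s}'|\lesssim k*\mu_{a,s}$ for $|\lambda|\le S'/2$.

We drop the labels and put
\[
\sigma=\vartheta^\lo-\theta_{s+1}-\theta_{s-1},\qquad F=e^{-i\sigma}\bigl(1-f+fe^{iy}\bigr)-1 .
\]
Then
\begin{equation}\label{eq:weak}
e^{i\vartheta^\hi}-1-F=e^{-i\vartheta^\lo}\xi .
\end{equation}
By (G1), the derivatives of $\vartheta^\lo$ and $F$ are bounded by a power of $\Lambda$ that does not depend on $B$. We may therefore apply (G2) to \eqref{eq:weak} multiplied by $k(\lambda_0-\lambda)\overline{F(\lambda)}$. This gives $k*|F|^2\lesssim k*(\vartheta^\hi)^2$, and hence
\[
k*|e^{i\sigma}-1|^2\lesssim k*\mu .
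\]
By (G3) the right side is $O(\ell^{-7})$ for $|\lambda|\le\frac34S'$. The function $\sigma$ is holomorphic for $|\Im\lambda|\le\varepsilon_1/2$, with a polynomially bounded derivative. Lemma~\ref{lem:phase}, applied on intervals of length $c\,\varepsilon_1$, shows that $\sigma$ stays within $1/100$ of a single number $2\pi n$ in this range.

Taylor expansion now gives
\[
\Im\bigl(e^{i\vartheta^\hi}-1-F\bigr)=\vartheta^\hi+(\sigma-2\pi n)-f\sin y+O\bigl(\mu+|e^{i\sigma}-1|^2\bigr).
\]
Here $\vartheta^\hi+\sigma=\vartheta(\cdot,\eta_0)-\theta_{s+1}-\theta_{s-1}$. Convolve with $k$ and with $k'$. The left side becomes negligible by \eqref{eq:weak} and (G2).

Finally, a shift of the contour shows that $k*\vartheta(\cdot,\eta_0)$ is the convolution of $\theta$ with $k(\cdot+i\eta_0)+k(\cdot-i\eta_0)$. This is a probability density with exponential tails and with first absolute moment $O(\varepsilon_0\ell)$. By (G1), $k*\vartheta(\cdot,\eta_0)-\theta$ and its derivative are negligible. This proves \eqref{eq:local}.

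\subsection{Absence of winding}
We show next that
\begin{equation}\label{eq:osc}
\text{for $s\le S$, the function $\theta_{a,s}$ stays within $1/40$ of a constant on $|\lambda|\le S'/8$.}
\end{equation}
Fix $a$ and let $s\in[s_1,s_2]\subset[1,2S]$ with $s_2-s_1\lesssim s/\ell^2$. Iterate \eqref{eq:local} along a simple random walk $w_n$ that starts at $s$ and is stopped at the first time $T_1$ at which it reaches $s_1$ or $s_2$. For $|\lambda|\le S'/4$ this gives
\begin{equation}\label{eq:poisson}
\theta_s=\mathrm{const}+\mathsf E\bigl[k_{T_1}*\theta_{w_{T_1}}\bigr]+O(\ell^{-4}).
\end{equation}
Indeed, the terms $f\sin y$ contribute $O(s^{-2}\mathsf E\,T_1)=O(\ell^{-4})$. For the terms $e$ we use that $\sup k_{n+1}$ and $\max_{s'}\mathsf P(w_n=s')$ are both $O((n+1)^{-1/2})$. By (G3) their total contribution is $O(\ell\cdot\ell^{-7})$.

Let $s\in\mathcal G$. If $s\le2\ell^2$, then (G1), (G4) and Lemma~\ref{lem:phase} on intervals of fixed length show that $\theta_s$ stays within $1/100$ of a constant.

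If $s>2\ell^2$, take $s_{1,2}=s\mp r$ with $r=\lfloor s/\ell^2\rfloor$. The kernel $\mathsf E\,k_{T_1}$ has the Fourier transform $1/\cosh(rp/2)$, so it equals $1/(r\cosh(\pi\lambda/r))$. By symmetry $w_{T_1}$ is independent of $T_1$. The main term in \eqref{eq:poisson} is therefore holomorphic for $|\Im\lambda|\le r/4$, with a polynomially bounded derivative. By (G4) it satisfies the hypothesis of Lemma~\ref{lem:phase} on intervals of length $cr$. Thus $\theta_s$ stays within $1/50$ of a constant for $|\lambda|\le S'/5$.

For $s\notin\mathcal G$, apply \eqref{eq:poisson} with the two neighbouring grid points. This proves \eqref{eq:osc}.

\subsection{Solution of the linear equation}
Let $s<S$. The function $y_{a,s}$ is a sum of at most five terms, so by \eqref{eq:osc} it varies by at most $\frac14$. Hence there is one integer $n$ with $|y-2\pi n|\le\pi+\frac14$ on the whole range, and there
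\[
|\sin y-(y-2\pi n)|\lesssim|e^{iy}-1|^2 .
\]
We may thus replace $\sin y$ by $y$ in \eqref{eq:local}. With new constants and errors, this gives the linearised T-system
\[
\theta_{a,s}=k*\Bigl((1-f_{a,s})(\theta_{a,s+1}+\theta_{a,s-1})+f_{a,s}\sum_{b\sim a}\theta_{b,s}\Bigr)+c_{a,s}+e_{a,s},
\]
where $|e|+|e'|\lesssim k*\mu$ for $|\lambda|\le S'/16$. Outside this range $e$ and $e'$ are polynomially bounded by (G1).

Differentiate, divide by $\psi_{a,s}$, and iterate along the Markov chain defined by \eqref{eq:psi}:
\[
\frac{\omega}{\psi_{a_0,s_0}}=\mathsf E\Biggl[\frac{(k_{T'}*\theta'_{a_{T'},s_{T'}})(0)}{\psi_{a_{T'},s_{T'}}}+\sum_{n<T'}\frac{(k_n*e'_{a_n,s_n})(0)}{\psi_{a_n,s_n}}\Biggr].
\]
The event $T>n_0$ contributes negligibly. In all other terms with $n\ge1$ we move the derivative onto the kernel. By \eqref{eq:osc} the first term is $O(S^{-2}\mathsf E\,T^{-1/2})=O(S^{-3})$. The sum is $O(\mathcal E)$, which is $O(S^{-3})$ by (G5). This proves \eqref{eq:goal} and Proposition~\ref{prop:main}.

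\section{The dynamical exponent}\label{sec:exp}

\subsection{Upper bound}
For small $\kappa$ take $\Lambda=1/\kappa$ and $\delta=\kappa^{2/3}$. By \eqref{eq:compl} and Proposition~\ref{prop:main},
\[
\nu(|\omega|>\kappa)\le\int(1-\chi)\,d\nu+\nu_\delta(|\omega|>\kappa)\lesssim\kappa^{-2/3}\log^C(1/\kappa).
\]
Inserting this into \eqref{eq:Delta} and summing over dyadic values of $|\omega|$ gives
\[
\Delta(t)\le\int\min(4,t^2\omega^2)\,d\nu\lesssim t^{2/3}\log^Ct .
\]

\subsection{Lower bound}
Let $a$ be a minuscule node. Then $W_{a,s}$ is irreducible under $\g$, and the adjoint representation occurs once in $\End W_{a,s}$. For a spinor node of $D_r$ and the vector representation $V$, its Lax matrix is the linear Lax matrix of \cite[Section~5.1]{F}.

Put $K(u)=\langle X_{W_{a,s}(u)},X_V\rangle$. Equation \eqref{eq:gram} for $\bA=V$ gives $|K|\le2\tau_V(q^2)$ on the real line. For $\bA=W_{a,s}(u)$ it gives, together with (R),
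\[
K(u)=c\,\psi_{a,s}u^{-2}+O(u^{-3})\qquad(u\to\infty),
\]
where $c>0$ is independent of $s$. The rational function $K(sx)$ has bounded degree, its poles are close to $\pm i/2$, and it is bounded for real $x$. Its coefficients are therefore bounded uniformly in $s$. By \eqref{eq:asym} there is a constant $x_0$ such that $|K'(x_0s)|\gtrsim1/s$ for all large $s$.

Let $W=W_{a,s}(x_0s)$, $\delta=s^{-2}$ and $\Lambda=t\ge s$. On $\End W$ we have $\mathcal M_vq=\gamma(v)q$ with
\[
\psi_{a,s}\bigl(1-\gamma(v)\bigr)=K(x_0s-v).
\]
In particular $\bar\gamma=\int\gamma\,d\rho$ satisfies $0\le1-\bar\gamma\lesssim s^{-2}$. Consider the overlap
\[
I=\int\overline{X_W}\;j\;d\nu_\delta=\frac12\sum_{k\ge0}\frac{\delta}{(1+\delta)^{k+1}}\Bigl(\langle X_W,\Psi^kj\rangle+\langle\Psi^kX_W,j\rangle\Bigr),
\]
and recall that $j=\partial_vX_{V(v)}$ at $v=0$.

By \eqref{eq:coc} and \eqref{eq:gram}, $\langle X_W,\Psi^kX_{V(v)}\rangle=\bar\gamma^kK(x_0s-v)$. The first sum therefore has the modulus
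\[
\frac{\delta\,|K'(x_0s)|}{1+\delta-\bar\gamma}\gtrsim\delta s .
\]
In the same way, the second sum is the derivative at $v=0$ of
\[
\delta\,\tau_V\bigl(q\,(1+\delta-\mathcal M)^{-1}(1-\mathcal M_W)\,q\bigr).
\]
Here $\mathcal M$ acts on $\End V(v)$, and $\mathcal M_W$ is defined like $\mathcal M_v$ with $W$ as the added line. The resolvent is $O(\ell^C)$ on the adjoint component by \eqref{eq:gap}. The derivatives of $\mathcal M$ and $\mathcal M_W$ are $O(1)$ by \eqref{eq:max}. So the second sum is $O(\delta\ell^C)$.

We now bound $I$ from above, using $|j|=|\omega|$. Proposition~\ref{prop:main} and \eqref{eq:om2} give
\[
\int_{|\omega|>1/t}|\omega|\,d\nu_\delta\lesssim\delta\,t^{1/3}\ell^C .
\]
For $|\omega|>1/t$ we use $|X_W|\le2$. For $|\omega|\le1/t$ we use the Cauchy-Schwarz inequality with two bounds:
\[
\int|X_W|^2d\nu_\delta\lesssim\delta s^4\ell^C,\qquad \int_{|\omega|\le1/t}\omega^2d\nu\lesssim\Delta(t)/t^2 .
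\]
They follow from Proposition~\ref{prop:loc} and from \eqref{eq:Delta}. Altogether
\[
\delta s\lesssim\delta\,t^{1/3}\ell^{C}+\delta^{1/2}s^2\ell^{C}\,\frac{\Delta(t)^{1/2}}t .
\]
Choose $s=\lceil t^{1/3}\ell^{C+1}\rceil$. Then the first term on the right can be absorbed, and
\[
\Delta(t)\gtrsim t^2s^{-4}\ell^{-2C}.
\]
This completes the proof of Theorem~\ref{thm}.

\section{Conclusion}\label{sec:conc}

We have shown that the charge transferred in the $\mathfrak{so}(2r)$ spin chain has the variance $t^{2/3}$ up to logarithms, and that the same holds in types $A$, $E_6$ and $E_7$, for every KR module at the sites. The exponent has a simple origin in the functional relations. The linearised T-system has the solutions $\psi_{a,s}$ and $\lambda\psi_{a,s}$, which are of degree two and three in the scale $S$ of the auxiliary module. They tie lengths of order $S^2$ to times of order $S^3$. The Lie algebra and the representation affect only the constants.

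The theorem does not cover the whole prediction of \cite{Super}. It concerns infinite temperature, it leaves logarithmic factors, and it does not identify the scaling function. A minuscule node is used in Appendix~\ref{app:KR} and in the lower bound, which excludes $E_8$. For algebras that are not simply laced the T-system contains further shifts, and we have not treated them.

\appendix

\section{Unitarity and growth of KR modules}\label{app:KR}

\subsection{Unitarity}
The Hermitian dual of $W_{a,s}(0)$ is irreducible and has the same $\g$-character. Its weight space $s\omega_a-\alpha_a$ is one-dimensional, so its Drinfeld roots form a single string and it is a KR module. The action of $J(x)$ on the highest weight vector shows that it is $W_{a,s}(0)$. Hence $W_{a,s}(0)$ carries a non-degenerate invariant Hermitian form. For a minuscule node and $s=1$ the module is irreducible under $\g$, and the form is definite.

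Suppose that $W=W_{a,s}(0)$ is unitary. The Hermitian dual of $E_{a,s}(0,\eta)$ is $E_{a,s}(0,-\eta)$. The matrix $\cR_{WW}(2i\eta)$ and its adjoint are both normalised intertwiners between these modules, so they coincide. This matrix is invertible for $0\le\eta<\frac12$ and is the identity at $\eta=0$. It is therefore positive, and it makes $E_{a,s}(0,\eta)$ unitary.

In orthonormal bases the generators are Hermitian matrices whose spectra stay bounded as $\eta\to\frac12$. A subsequence converges to a unitary module with the same traces as $E_{a,s}(0,\frac12)$. By (T), the irreducible modules $Z_{a,s}$ and $N_{a,s}$ are unitary. Their invariant forms are the products of the forms of their tensor factors, so each factor is unitary. Starting from the minuscule node, induction reaches all $a$ and $s$.

\subsection{Growth}
Let $D_a>0$ be the degree of the polynomial $d_{a,s}$. By (T),
\[
f_{a,s}=1-\frac{d_{a,s+1}d_{a,s-1}}{d_{a,s}^2}=\frac{\prod_{b\sim a}d_{b,s}}{d_{a,s}^2}.
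\]
The first expression gives $f_{a,s}=D_as^{-2}+O(s^{-3})$. The second then gives $2D_a-\sum_{b\sim a}D_b=2$.

The $\psi_{a,s}$ are positive rational functions of $s$. Let $\beta$ be their largest degree, and let $c_a\ge0$ be the coefficients of $s^\beta$. The leading order of \eqref{eq:psi} reads
\[
\beta(\beta-1)\,c_a=D_a\Bigl(2c_a-\sum_{b\sim a}c_b\Bigr).
\]
As the Dynkin diagram is connected, all $c_a$ are positive. Summing over $a$ gives $\beta(\beta-1)=2$.

If $\beta=-1$, then $\psi_{a,s}/D_a$ attains a positive maximum. At this point the right side of \eqref{eq:psi} is at most $2\psi_{a,s}(1-f_{a,s}/D_a)$, which is impossible. Hence $\beta=2$, and \eqref{eq:asym} follows.

\section{A lemma on phases}

\begin{lemma}\label{lem:phase}
Let $F$ be holomorphic for $|z|<3$ and real on the real line, with $|F'|\le\Lambda^C$. If $\int_{-1}^1|e^{iF}-1|^2\le\ell^{-3}$ and $\Lambda$ is large, then $F$ stays within $1/100$ of one element of $2\pi\mathbb Z$ on $[-1,1]$.
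\end{lemma}

\begin{proof}
On $[-1,1]$, $F$ differs by at most $\Lambda^{-1}$ from a Taylor polynomial $p$ of degree $n=O(\ell)$. Let $M=\max_{[-1,1]}|p'|$. Markov's inequality for polynomials gives $|p''|\le n^2M$, so $|p'|\ge M/2$ on an interval of length $1/(2n^2)$.

If $M\ge100n^2$, then $e^{ip}$ winds around the circle several times on this interval, at a speed between $M/2$ and $M$. This gives $\int|e^{iF}-1|^2\gtrsim n^{-2}$, contrary to the hypothesis. Thus $M<100n^2$.

A point with $|e^{iF}-1|\ge1/200$ would now give $\int|e^{iF}-1|^2\gtrsim n^{-2}$ as well. There is no such point, and the claim follows by continuity.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ZZ} A.~B. Zamolodchikov and Al.~B. Zamolodchikov, \emph{Factorized S-matrices in two dimensions as the exact solutions of certain relativistic quantum field theory models}, Ann. Phys. 120 (1979) 253.
\bibitem{Res} N.~Yu. Reshetikhin, \emph{Integrable models of quantum one-dimensional magnets with $O(n)$ and $Sp(2k)$ symmetry}, Theor. Math. Phys. 63 (1985) 555.
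\bibitem{F} R. Frassek, \emph{Oscillator realisations associated to the D-type Yangian: Towards the operatorial Q-system of orthogonal spin chains}, Nucl. Phys. B 956 (2020) 115063.
\bibitem{FFK} G. Ferrando, R. Frassek and V. Kazakov, \emph{QQ-system and Weyl-type transfer matrices in integrable $SO(2r)$ spin chains}, arXiv:2008.04336.
\bibitem{ESV} S. Ekhammar, H. Shu and D. Volin, \emph{Extended systems of Baxter Q-functions and fused flags I: simply-laced case}, arXiv:2008.10597.
\bibitem{FKT} R. Frassek, I. Karpov and A. Tsymbaliuk, \emph{Transfer matrices of rational spin chains via novel BGG-type resolutions}, arXiv:2112.12065.
\bibitem{HZ} D. Hernandez and H. Zhang, \emph{Shifted Yangians and polynomial R-matrices}, arXiv:2103.10993.
\bibitem{Z} M. \v Znidari\v c, \emph{Spin transport in a one-dimensional anisotropic Heisenberg model}, Phys. Rev. Lett. 106 (2011) 220601.
\bibitem{LZP} M. Ljubotina, M. \v Znidari\v c and T. Prosen, \emph{Kardar-Parisi-Zhang physics in the quantum Heisenberg magnet}, Phys. Rev. Lett. 122 (2019) 210602.
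\bibitem{GV} S. Gopalakrishnan and R. Vasseur, \emph{Kinetic theory of spin diffusion and superdiffusion in XXZ spin chains}, Phys. Rev. Lett. 122 (2019) 127202.
\bibitem{Super} E. Ilievski, J. De Nardis, S. Gopalakrishnan, R. Vasseur and B. Ware, \emph{Superuniversality of superdiffusion}, Phys. Rev. X 11 (2021) 031023.
\bibitem{Ye} B. Ye et al., \emph{Universal Kardar-Parisi-Zhang dynamics in integrable quantum systems}, Phys. Rev. Lett. 129 (2022) 230602.
\bibitem{IDMP} E. Ilievski, J. De Nardis, M. Medenjak and T. Prosen, \emph{Superdiffusion in one-dimensional quantum lattice models}, Phys. Rev. Lett. 121 (2018) 230602.
\bibitem{Doyon} B. Doyon, \emph{Diffusion and superdiffusion from hydrodynamic projections}, arXiv:1912.01551.
\bibitem{IMP} E. Ilievski, M. Medenjak and T. Prosen, \emph{Quasilocal conserved operators in the isotropic Heisenberg spin-1/2 chain}, Phys. Rev. Lett. 115 (2015) 120601.
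\bibitem{IQDB} E. Ilievski, E. Quinn, J. De Nardis and M. Brockmann, \emph{String-charge duality in integrable lattice models}, J. Stat. Mech. (2016) 063101.
\bibitem{Bax} R.~J. Baxter, \emph{Solvable eight-vertex model on an arbitrary planar lattice}, Phil. Trans. R. Soc. A 289 (1978) 315.
\bibitem{Maz} P. Mazur, \emph{Non-ergodicity of phase functions in certain systems}, Physica 43 (1969) 533.
\bibitem{GTL} S. Gautam and V. Toledano Laredo, \emph{Meromorphic tensor equivalence for Yangians and quantum loop algebras}, Publ. Math. IH\'ES 125 (2017) 267.
\bibitem{Dr} V.~G. Drinfeld, \emph{Hopf algebras and the quantum Yang-Baxter equation}, Soviet Math. Dokl. 32 (1985) 254.
\bibitem{Ch} V. Chari, \emph{Braid group actions and tensor products}, Int. Math. Res. Not. (2002) 357.
\bibitem{Tan} Y. Tan, \emph{Braid group actions and tensor products for Yangians}, arXiv:1510.01533.
\bibitem{Nak} H. Nakajima, \emph{$t$-analogs of $q$-characters of Kirillov-Reshetikhin modules of quantum affine algebras}, Represent. Theory 7 (2003) 259.
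\bibitem{Her} D. Hernandez, \emph{The Kirillov-Reshetikhin conjecture and solutions of T-systems}, J. reine angew. Math. 596 (2006) 63.
\bibitem{FL} G. Fourier and P. Littelmann, \emph{Weyl modules, Demazure modules, KR-modules, crystals, fusion products and limit constructions}, Adv. Math. 211 (2007) 566.
\bibitem{DFK} P. Di Francesco and R. Kedem, \emph{Proof of the combinatorial Kirillov-Reshetikhin conjecture}, Int. Math. Res. Not. (2008) rnn006.
\bibitem{Ar} H. Araki, \emph{Gibbs states of a one dimensional quantum lattice}, Commun. Math. Phys. 14 (1969) 120.
\bibitem{Pot} V.~P. Potapov, \emph{The multiplicative structure of $J$-contractive matrix functions}, Amer. Math. Soc. Transl. (2) 15 (1960) 131.
\end{thebibliography}

\end{document}
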